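# Dirichlet–regularity duality for elliptic systems of any order, and a dimension-free $L^p$ range for the bilaplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kilty and Shen proved that, for $\Delta^2$ on a Lipschitz domain, the $L^q$ Dirichlet problem, the $L^{q'}$ regularity problem and a bilinear estimate are equivalent. We prove this for all real symmetric constant-coefficient elliptic systems of any order. We also enlarge the known solvability range for $\Delta^2$ in every dimension $d\ge8$. In particular, in all dimensions the Dirichlet problem is solvable for $2\le q\le10/3$ and the regularity problem for $10/7\le p\le2$. The previously known ranges shrink to $\{2\}$ as $d\to\infty$.

## 1. Setting and results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain with connected boundary. Connectedness enters only through the results quoted in Section 2. Let $n$ be the outer normal, $\delta(x)=\operatorname{dist}(x,\partial\Omega)$, and $\tau_{ij}=n_i\partial_j-n_j\partial_i$. We write $\|\cdot\|_p$ for the norm of $L^p(\partial\Omega)$.

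For a large fixed aperture $\kappa$, put
$$\mathcal C(Q)=\{x\in\Omega:|x-Q|<\kappa\delta(x)\},\qquad F^*(Q)=\sup_{\mathcal C(Q)}|F|,\qquad N_ku=\sum_{j\le k}(\nabla^ju)^*.$$

Let
$$L=(-1)^m\sum_{|\alpha|=|\beta|=m}A_{\alpha\beta}\partial^{\alpha+\beta}.$$
Here the $A_{\alpha\beta}$ are real constant square matrices, and $\sum A_{\alpha\beta}\xi^{\alpha+\beta}$ is symmetric and positive definite for $\xi\ne0$. We may assume $A_{\alpha\beta}=A_{\beta\alpha}=A_{\alpha\beta}^T$. Set
$$\|f\|_{D,q}=\sum_{|\alpha|\le m-1}\|\partial^\alpha f\|_q,\qquad
\|f\|_{R,p}=\|f\|_{D,p}+\sum_{|\alpha|=m-1}\sum_{i,j}\|\tau_{ij}\partial^\alpha f\|_p .$$
Let $WA^{k,p}$ be the closure in $L^p(\partial\Omega)$ of the arrays $(\partial^\alpha f)_{|\alpha|\le k}$ with $f\in C_c^\infty(\mathbb R^d)$.

The Dirichlet data of a solution of $Lu=0$ are the nontangential limits of $\partial^\alpha u$, $|\alpha|\le m-1$. We consider two properties.

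* $(D)_q$: for each datum $f\in WA^{m-1,q}$ there is a unique solution with $N_{m-1}u\in L^q$, and $\|N_{m-1}u\|_q\le C\|f\|_{D,q}$.
* $(R)_p$: for each datum $f\in WA^{m,p}$ there is a unique solution with $N_mu\in L^p$. Moreover $\|N_mu\|_p\le C\|f\|_{R,p}$, and $\nabla^mu$ has nontangential limits a.e.

Define the symmetric form
$$a_U(u,v)=\int_U\sum\partial^\alpha u\cdot A_{\alpha\beta}\partial^\beta v,\qquad a=a_\Omega .$$
For $f\in C_c^\infty(\mathbb R^d)$, let $u_f\in f+H_0^m(\Omega)$ solve $Lu_f=0$, and put
$$\Lambda[f,g]=a(u_f,u_g)=a(f,u_g)=a(u_f,g).$$
For $a(u,v)=\int_\Omega\Delta u\,\Delta v$ this is, up to sign, the form of Kilty and Shen.

### Previous results

The following are the best results known to me.

*Duality.* Building on Verchota [V1, V2], Kilty and Shen proved $(D)_{p'}\Leftrightarrow(R)_p$ on a given Lipschitz domain for $m=1$ in [KS2] and for $L=\Delta^2$ in [KS1]. In [KS2, §1] they ask whether this extends to higher order equations and systems.

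*General systems.* Shen [S1] proved $(D)_q$ for $d\ge4$ and $2-\varepsilon<q<\frac{2(d-1)}{d-3}+\varepsilon$.

*The bilaplacian.* The sharp range is known for $d\le7$, and it contains $2\le q\le4$. For $d\ge5$, $(D)_q$ can fail for any $q>4$. See [S1] for both facts. For $d\ge8$, Shen [S2] proved $(D)_q$ for
$$2-\varepsilon<q<2+\frac4{d-\lambda_d}+\varepsilon,\qquad \lambda_d=\frac{d+10+2\sqrt{2(d^2-d+2)}}7 .$$
The dual range for $(R)_p$ is [KS1, Theorem 1.3].

### New results

**Theorem 1.** *Let $L$ be as above, of any order $2m$. Let $1<p<\infty$ and $1/p+1/q=1$. The following are equivalent:*

1. $(D)_q$ *holds in* $\Omega$.
2. $(R)_p$ *holds in* $\Omega$.
3. $|\Lambda[f,g]|\le C\|f\|_{R,p}\|g\|_{D,q}$ *for all* $f,g\in C_c^\infty(\mathbb R^d)$.

This answers the question of Kilty and Shen. Combined with [S1, Corollary 1.14 and Theorems 1.15, 1.16], it gives the following.

**Corollary.** *For every such $L$ and $d\ge4$, $(R)_p$ holds for $\frac{2(d-1)}{d+1}-\varepsilon<p<2+\varepsilon$. This range is sharp for $(-\Delta)^m$ when $4\le d\le2m+1$. For $(-\Delta)^m$ with $m\ge2$ and $d=2m+2$, the sharp range is $\frac{2m}{m+1}-\varepsilon<p<2+\varepsilon$.*

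For $d\ge8$, let $\theta_d$ be the unique root in $(0,d-4)$ of
$$\sqrt{d^2-\theta^2}+\sqrt{(d-4)^2-\theta^2}=2\theta. \tag{1.1}$$

**Theorem 2.** *Let $L=\Delta^2$ and $d\ge8$. There is $\varepsilon=\varepsilon(\Omega)>0$ such that $(D)_q$ and $(R)_{q'}$ hold whenever*
$$2-\varepsilon<q<\max\Big\{\frac{10}3+\varepsilon,\ 2+\frac4{d-2-\theta_d}\Big\}.$$

The upper endpoints for $q$, rounded, compare as follows.

| $d$ | 8 | 9 | 10 | 11 | 12 | $\to\infty$ |
|---|---|---|---|---|---|---|
| [S2], [KS1] | 3.70 | 3.42 | 3.22 | 3.07 | 2.96 | $\to2$ |
| Theorem 2 | 3.91 | 3.74 | 3.57 | 3.42 | $10/3$ | $10/3$ |

Since $d-\lambda_d>3$ for $d\ge10$, the improvement is strict for every $d\ge8$. I do not decide whether the range extends to $q=4$.

The exponent $10/3$ comes from an estimate that requires no boundary regularity.

**Theorem 3.** *Let $d\ge5$ and $\ell=4d/(d+4)$, and let $U\subset\mathbb R^d$ be any bounded open set. Suppose $v\in H_0^2(U)$ satisfies*
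$$\Big|\int\Delta v\,\Delta\psi\Big|\le M\|\Delta\psi\|_{L^{\ell'}}\qquad\text{for all }\psi\in C_c^\infty(U).$$
*Then $\|\nabla v\|_{L^4}\le C_dM$.*

Earlier work follows Maz'ya [M] and tests the equation against $|x|^{-\theta}v$. The main new idea here is to use a weight that depends on the solution:
$$w=\tfrac14v^2+(-\Delta)^{-1}|\nabla v|^2.$$

## 2. Quoted results

Besides textbook facts, we use the following four results.

**(K1) $L^2$ theory** [PV, V3]. $(D)_s$ and $(R)_s$ hold for $|s-2|<\varepsilon$.

The $(R)_2$ solution with smooth datum $f$ lies in $f+H_0^m(\Omega)$, so it equals $u_f$. If $(D)_s$ or $(R)_s$ holds for some $s$, its solution with datum $f$ is also $u_f$, by uniqueness at the exponent $\min(s,2)$.

**(K2) Square functions** [DKPV]. Put $S(F)(Q)^2=\int_{\mathcal C(Q)}|\nabla F|^2|x-Q|^{2-d}dx$. If $Lu=0$ in $\Omega$, $k\ge m-1$ and $1<s<\infty$, then
$$\|S(\nabla^ku)\|_s\le C\|(\nabla^ku)^*\|_s,\qquad
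\|(\nabla^ku)^*\|_s\le C\|S(\nabla^ku)\|_s+C\sup_K|\nabla^ku|$$
for a fixed compact $K\subset\Omega$. The case $k>m-1$ follows by differentiating $u$. Changing the aperture gives equivalent norms.

**(K3) Potentials** [CMM]; see also [MM]. $L$ has a fundamental matrix $\Gamma$, smooth away from $0$, with $\nabla^{2m-1}\Gamma$ odd and homogeneous of degree $1-d$. For $|\gamma|\le2m-1$, $1<s<\infty$ and $g\in L^s(\partial\Omega)$, the function
$$x\mapsto\int_{\partial\Omega}\partial^\gamma\Gamma(y-x)g(y)\,d\sigma(y)$$
has nontangential limits a.e. Its nontangential maximal function has $L^s$ norm at most $C\|g\|_s$.

**(K4) Shen's real-variable theorem** [S3]; see [KS2, Theorem 3.3]. Write $\langle F\rangle_{s,I}=(|I|^{-1}\int_I|F|^s)^{1/s}$. Let $I_0\subset\mathbb R^{d-1}$ be a cube, $2<q<s$, $\lambda\ge2$, $F\in L^2(2I_0)$ and $g\in L^q(2I_0)$. Suppose that for every dyadic subcube $I\subset I_0$ below a fixed size we have $|F|\le F_I+R_I$ on $2I$, where
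$$\langle F_I\rangle_{2,2I}\le C\langle g\rangle_{2,\lambda I},\qquad
\langle R_I\rangle_{s,2I}\le C\big(\langle F\rangle_{2,\lambda I}+\langle g\rangle_{2,\lambda I}\big).$$
Then $\|F\|_{L^q(I_0)}\le C'\big(\|F\|_{L^2(2I_0)}+\|g\|_{L^q(2I_0)}\big)$.

## 3. Proof of Theorem 1

We follow the plan of [KS1], including Verchota's use of vertical primitives. The next lemma replaces the computations there that are specific to $\Delta^2$.

**Lemma 3.1.** *Let $U$ be a Lipschitz open set and $F\in C_c^\infty(\mathbb R^d)$. Let $H$ be smooth near $\overline U\cap\operatorname{supp}F$, and let $|\alpha|=|\mu|=k$. Then*
$$\int_U(\partial^\alpha F\cdot\partial^\mu H-\partial^\mu F\cdot\partial^\alpha H)$$
*is a sum of at most $k$ terms of the form*
$$\int_{\partial U}\tau_{ij}\partial^{\alpha'}F\cdot\partial^{\mu'}H
=-\int_{\partial U}\partial^{\alpha'}F\cdot\tau_{ij}\partial^{\mu'}H,\qquad|\alpha'|=|\mu'|=k-1.$$

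*Proof.* For $k=1$, apply the divergence theorem to
$$\partial_jF\cdot\partial_iH-\partial_iF\cdot\partial_jH
=\partial_i(H\cdot\partial_jF)-\partial_j(H\cdot\partial_iF)
=\partial_j(F\cdot\partial_iH)-\partial_i(F\cdot\partial_jH).$$
In general, exchange the derivatives one pair at a time. ∎

**Lemma 3.2.** *If $v\in H^m(\Omega)$, $Lv=0$ and $f\in C_c^\infty(\mathbb R^d)$, then*
$$|a(f,v)|\le C\|f\|_{R,p}\|N_{m-1}v\|_q,\qquad |a(f,v)|\le C\|f\|_{D,q}\|N_mv\|_p .$$

*Proof.* Let $(k,s)$ be $(m-1,q)$ or $(m,p)$, and assume $\mathcal B=\|N_kv\|_s<\infty$. By interior estimates, each derivative of $v$ is $O(\mathcal B)$ on compact subsets of $\Omega$.

*Step 1: a primitive of $v$.* Multiplication by a smooth cutoff is bounded for both norms of $f$. Also, $a(f,v)=0$ if $f$ vanishes near $\partial\Omega$. By a partition of unity we may therefore assume that $\operatorname{supp}f\subset B(0,r/2)$ and that $\Omega$ coincides with $\{x_d>\eta(x')\}$ in $B(0,20Mr)$. Here $\eta(0)=0$, $|\nabla\eta|\le M$ and $M\ge1$.

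Put $h_0=4Mr$ and
$$\mathcal O=\{x:\ \eta(x')+10M(|x'|-r)_+<x_d<h_0\}\subset\Omega\cap\{|x'|<2r\}.$$
This domain is star-shaped with respect to a small ball about $(0,3Mr)$, so it is Lipschitz. For $|x'|<3r$ and $\eta(x')<x_d<5Mr$, define
$$V(x)=\int_{h_0}^{x_d}\frac{(x_d-t)^{m-1}}{(m-1)!}\,v(x',t)\,dt .$$
Then $\partial_d^mV=v$. The disc $\{|x'|\le3r,\ x_d=h_0\}$ is compact in $\Omega$, so each derivative of $V$ is $O(\mathcal B)$ there.

Since $\partial_d^mLV=0$, the function $LV$ is a polynomial in $x_d$. Its coefficients, and each of their derivatives, are $O(\mathcal B)$. Choose $\chi\in C_c^\infty(\{|x'|<3r\})$ equal to $1$ near $\overline{\mathcal O}$, and set $Z=\Gamma*(\chi LV)$. Then $L(V-Z)=0$ in $\mathcal O$, and each derivative of $Z$ is $O(\mathcal B)$ there.

*Step 2: estimate of $V$.* We use Stein's argument [St, Ch. VII]. On $\mathcal O$, the height $z(x)=x_d-\eta(x')$ is comparable to $\delta(x)$. For $Q\in\partial\mathcal O$, put $\widehat Q=(Q',\eta(Q'))$.

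Let $x$ lie in the approach region of $\mathcal O$ at $Q$. Then $|x-Q|\le\kappa z(x)$, and hence $|x-\widehat Q|\le Cz(x)$. So the vertical segment from $x$ up to height $h_0$ lies in an approach region $\mathcal C'(\widehat Q)$ of $\Omega$ with a fixed larger aperture. Let
$$J(t)=\sup\{|\nabla^{k+m+1}v(y)|:\ y\in\mathcal C'(\widehat Q)\cap\mathcal O,\ z(y)=t\},$$
with $\sup\emptyset=0$. Interior estimates for the solution $\nabla^{k+1}v$ give
$$\int_0^\infty t^{2m+1}J(t)^2dt\le C\,\widetilde S(\nabla^kv)(\widehat Q)^2,$$
where $\widetilde S$ has a still larger aperture. Taylor's formula in $x_d$ gives
$$|\nabla^{k+m+1}V(x)|\le C\mathcal B+C\int_{|x-Q|/\kappa}^\infty t^{m-1}J(t)\,dt .$$
Now use polar coordinates about $Q$ and Hardy's inequality $\int_0^\infty\rho\,(\int_\rho^\infty g)^2d\rho\le\int_0^\infty\rho^3g^2d\rho$. We obtain
$$S_{\mathcal O}(\nabla^{k+m}V)(Q)\le C\mathcal B+C\widetilde S(\nabla^kv)(\widehat Q).$$

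The map $Q\mapsto\widehat Q$ is bi-Lipschitz on each of the two faces of $\partial\mathcal O$. Apply (K2) to $v$ in $\Omega$ and to $V-Z$ in $\mathcal O$. It follows that the nontangential maximal function of $\nabla^{k+m}V$ in $\mathcal O$ has $L^s$ norm at most $C\mathcal B$. In particular, for small $\epsilon>0$,
$$\int_{|x'|<r/2}|\nabla^{k+m}V(x',\eta(x')+\epsilon)|^sdx'\le C\mathcal B^s. \tag{3.1}$$

*Step 3: integration by parts.* Let $U=\{x_d>\eta(x')+\epsilon\}$. Apply Lemma 3.1 with $\partial^\mu=\partial_d^m$ and $H=A_{\alpha\beta}\partial^\beta V$. This gives
$$a_U(f,v)=(-1)^m\int_U\partial_d^mf\cdot LV+\text{boundary terms}.$$
The boundary terms pair $\tau_{ij}\nabla^{m-1}f$ with $\nabla^{2m-1}V$. In their second form they pair $\nabla^{m-1}f$ with $\nabla^{2m}V$. Use the first form if $k=m-1$ and the second if $k=m$, and apply Hölder's inequality and (3.1).

In the solid integral, integrate by parts $m$ times in $x_d$. Since $\partial_d^mLV=0$, this integral is bounded by $C\mathcal B\sum_{j<m}\int_{\partial U}|\partial_d^jf|$. Letting $\epsilon\to0$ proves both inequalities. ∎

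**Each of (1) and (2) implies (3).** Under $(D)_q$, apply the first inequality of Lemma 3.2 to $\Lambda[f,g]=a(f,u_g)$. Under $(R)_p$, apply the second to $\Lambda[f,g]=a(g,u_f)$.

**(3) implies existence in (1) and (2).** Fix a unit vector $e$. For $x\in\Omega$ put $\Gamma^x(y)=\Gamma(y-x)e$, and let $\Omega^-=\mathbb R^d\setminus\overline\Omega$.

The function equal to $u_f$ in $\Omega$ and to $f$ in $\Omega^-$ belongs to $H^m(\mathbb R^d)$, has compact support, and is smooth near $x$. Hence
$$u_f(x)\cdot e=a_{\Omega^-}(f,\Gamma^x)+a(u_f,\Gamma^x).$$
We have $a(u_f,\chi\Gamma^x)=0$ for $\chi\in C_c^\infty(\Omega)$. So the last term equals $\Lambda[f,\Gamma^x]$, where $\Gamma^x$ stands for any test function agreeing with it near $\partial\Omega$. Differentiating in $x$, for $|\mu|=k\le m$,
$$(-1)^k\partial^\mu u_f(x)\cdot e=a_{\Omega^-}(f,\partial^\mu\Gamma^x)+\Lambda[f,\partial^\mu\Gamma^x]. \tag{3.2}$$

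Consider the first term of (3.2). In each summand, move $m-k$ derivatives from $f$ to $\Gamma^x$ by integration by parts. Then exchange the remaining $k$ derivatives on $f$ with $\partial^\mu$, using Lemma 3.1. The solid integrals add up to $\pm\int_{\Omega^-}\partial^\mu f\cdot L\Gamma^x=0$.

Every boundary term has at most $2m-1$ derivatives on $\Gamma^x$. The densities have $L^s$ norm at most $C\|f\|_{D,s}$ if $k\le m-1$, and at most $C\|f\|_{R,s}$ if $k=m$.

For the second term of (3.2), use (3), the symmetry of $\Lambda$ and the Hahn–Banach theorem. They give two representations,
$$\Lambda[f,g]=\sum_{|\gamma|\le m-1}\int_{\partial\Omega}h_\gamma\cdot\partial^\gamma g=\sum_{|\gamma|\le m}\int_{\partial\Omega}\tilde h_\gamma\cdot\partial^\gamma g,$$
with $\|h_\gamma\|_p\le C\|f\|_{R,p}$ and $\|\tilde h_\gamma\|_q\le C\|f\|_{D,q}$. Insert $g=\partial^\mu\Gamma^x$, with $k\le m$ in the first and $k\le m-1$ in the second. Again at most $2m-1$ derivatives fall on $\Gamma^x$.

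By (K3),
$$\|N_mu_f\|_p\le C\|f\|_{R,p},\qquad\|N_{m-1}u_f\|_q\le C\|f\|_{D,q}. \tag{3.3}$$
Convergence in these maximal norms preserves the equation and the existence of nontangential limits. Existence for general data follows by density.

**(3) implies uniqueness in (1) and (2).** Let $u$ solve either problem with zero data. Fix $x$ and put $G=\Gamma^x-u_{\Gamma^x}$. Then $G$ has zero Dirichlet data. By (3.3), $N_mG\in L^p$ and $N_{m-1}G\in L^q$, once the approach regions are truncated to stay away from $x$.

Take a cutoff $\varphi$ with $\varphi=0$ for $\delta\le\epsilon$, $\varphi=1$ for $\delta\ge2\epsilon$, and $|\nabla^j\varphi|\le C\epsilon^{-j}$. Then $u(x)\cdot e=a(\varphi u,G)$ and $a(u,\varphi G)=0$. Subtracting,
$$|u(x)\cdot e|\le C\sum_{j,k\le m}\epsilon^{j+k-2m}\int_{\epsilon\le\delta\le2\epsilon}|\nabla^ju||\nabla^kG| .$$

Label the pair $u,G$ as $X,Y$, so that $N_mX\in L^p$ and $N_{m-1}Y\in L^q$. Let $F^*_\epsilon$ be the maximal function over points with $\delta\le C\epsilon$. In each chart, integrate along the vertical segment from a boundary point $Q$. At the points of the layer above $Q$ this gives
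$$|\nabla^jX|\le C\epsilon^{m-j}(\nabla^mX)^*_\epsilon(Q),\qquad
|\nabla^kY|\le C\epsilon^{m-1-k}(\nabla^{m-1}Y)^*_\epsilon(Q).$$
For $k=m$, the second bound is an interior estimate. Therefore
$$|u(x)\cdot e|\le C\|(\nabla^mX)^*_\epsilon\|_p\,\|(\nabla^{m-1}Y)^*_\epsilon\|_q .$$
The last factor tends to $0$ by dominated convergence, because $Y$ has zero data. Hence $u=0$, and Theorem 1 is proved. ∎

## 4. A quartic inequality and the proof of Theorem 3

In this section $d\ge5$, integrals are over $\mathbb R^d$, subscripts $i,j$ denote derivatives, and repeated indices are summed. For a real compactly supported $v\in C^{1,1}(\mathbb R^d)$, put
$$b=|\nabla v|^2,\qquad h=v\Delta v,\qquad\phi=(-\Delta)^{-1}b\ge0,\qquad w=\phi+\tfrac14v^2,$$
where $(-\Delta)^{-1}$ is the Newtonian potential. Define
$$E=\int\phi|\nabla^2v|^2+\int b^2+\int h^2 .$$

**Lemma 4.1.** $\displaystyle\int\Delta v\,\Delta(wv)\ge\frac1{10}E$.

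*Proof.* Mollifications of $v$ converge in $W^{2,s}$ for every $s<\infty$, and the corresponding potentials $\phi$ converge in $C^2_{\rm loc}$. So we may assume $v\in C_c^\infty$.

Direct differentiation gives
$$\Delta h=(\Delta v)^2+2\nabla v\cdot\nabla\Delta v+v\Delta^2v,$$
$$\partial_i\partial_j(v_iv_j)=(\Delta v)^2+2\nabla v\cdot\nabla\Delta v+|\nabla^2v|^2 .$$
Subtract, multiply by $\phi$, and integrate using $\Delta\phi=-b$:
$$\int\phi\,v\Delta^2v=\int\phi|\nabla^2v|^2-\int bh-\int\phi_{ij}v_iv_j. \tag{4.1}$$

Let $\Phi=\phi+\frac12v^2$. Then $\Delta\Phi=h$ and $\Phi$ vanishes at infinity. Hence $\|\nabla^2\Phi\|_{L^2}=\|h\|_{L^2}$. Also $\Phi_{ij}=\phi_{ij}+v_iv_j+vv_{ij}$, and
$$\int vv_{ij}v_iv_j=\frac12\int v\nabla v\cdot\nabla b=-\frac12\int b(b+h).$$
It follows that
$$-\int\phi_{ij}v_iv_j=-\int\Phi_{ij}v_iv_j+\frac12\int b^2-\frac12\int bh. \tag{4.2}$$
Finally,
$$\frac14\int v^3\Delta^2v=\frac14\int\Delta v\,\Delta(v^3)=\frac34\int h^2+\frac32\int bh. \tag{4.3}$$

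Insert (4.2) into (4.1) and add (4.3). The terms $\int bh$ cancel, and we obtain
$$\int\Delta v\,\Delta(wv)=\int\phi|\nabla^2v|^2+\frac12\int b^2+\frac34\int h^2-\int\Phi_{ij}v_iv_j .$$
The matrix $(v_iv_j)$ has Hilbert–Schmidt norm $b$. Thus
$$\Big|\int\Phi_{ij}v_iv_j\Big|\le\|h\|_{L^2}\|b\|_{L^2}\le\frac25\int b^2+\frac58\int h^2,$$
which proves the lemma. ∎

**Lemma 4.2.** $\|\Delta(wv)\|_{L^{\ell'}}\le C_dE^{3/4}$, *where* $1/\ell'=3/4-1/d$.

*Proof.* We have $\Delta w=\frac12(h-b)$, and $w$ vanishes at infinity. The Sobolev inequalities give
$$\|w\|_{L^{2d/(d-4)}}+\|\nabla w\|_{L^{2d/(d-2)}}+\|\Delta w\|_{L^2}\le CE^{1/2},$$
$$\|v\|_{L^{4d/(d-4)}}\le C\|\nabla v\|_{L^4}\le CE^{1/4}.$$
Moreover
$$\int w(\Delta v)^2\le d\int\phi|\nabla^2v|^2+\frac14\int h^2\le dE.$$
Apply Hölder's inequality to the three terms of
$$\Delta(wv)=\sqrt w\,(\sqrt w\,\Delta v)+2\nabla w\cdot\nabla v+v\Delta w .$$
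In each term, the reciprocals of the two exponents add up to $3/4-1/d$. ∎

*Proof of Theorem 3.* By Hahn–Banach, there is $F\in L^\ell(U)$ with $\|F\|_{L^\ell}\le M$ and
$$\int\Delta v\,\Delta\psi=\int F\Delta\psi\qquad(\psi\in C_c^\infty(U)).$$
Since $\ell>2$, this says that $\Delta v$ is the orthogonal projection of $F$ onto $\Delta H_0^2(U)\subset L^2(U)$.

Exhaust $U$ by increasing smooth open sets $U_k$, and choose $F_k\in C_c^\infty(U)$ converging to $F$ in $L^\ell$. Let $v^{(k)}\in H_0^2(U_k)$ solve the same problem in $U_k$ with $F_k$ in place of $F$. The spaces $\Delta H_0^2(U_k)$ increase and have dense union in $\Delta H_0^2(U)$. Hence $v^{(k)}\to v$ in $H^2$.

Each $v^{(k)}$ is smooth on $\overline{U_k}$, so its zero extension is $C^{1,1}$. Form $w$ and $E$ from $v^{(k)}$. Then $E<\infty$ and $wv^{(k)}\in H_0^2(U_k)$. By the two lemmas,
$$\tfrac1{10}E\le\int F_k\,\Delta(wv^{(k)})\le C_d\|F_k\|_{L^\ell}E^{3/4}.$$
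Thus $\|\nabla v^{(k)}\|_{L^4}\le E^{1/4}\le C_d\|F_k\|_{L^\ell}$. Fatou's lemma completes the proof. ∎

## 5. Power weights

The next lemma gives the extra gain in dimensions $8$ to $11$. It belongs to Maz'ya's method of weighted positivity [M]; see also [E, S2]. We diagonalize the quadratic form exactly.

**Lemma 5.1.** *Let $d\ge8$ and $0<\theta<\theta_d$. There is $c>0$ such that, for all real $v\in C_c^\infty(\mathbb R^d\setminus\{0\})$,*
$$\int\Delta v\,\Delta(|x|^{-\theta}v)\ge c\int v^2|x|^{-\theta-4}.$$

*Proof.* Write $v(r\omega)=r^{(4-d+\theta)/2}z(\log r,\omega)$. The integral on the right equals $\|z\|^2_{L^2(\mathbb R\times S^{d-1})}$.

For a spherical harmonic $\mathcal Y$ of degree $k$, put $\nu=k+\frac{d-2}2$. Then
$$\Delta(r^\lambda\mathcal Y)=\big[(\lambda+\tfrac{d-2}2)^2-\nu^2\big]r^{\lambda-2}\mathcal Y.$$
Expand $z$ in spherical harmonics and take the Fourier transform in $\log r$. The left side becomes the quadratic form with multiplier
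$$\operatorname{Re}\Big\{\big[(1+\tfrac\theta2+i\xi)^2-\nu^2\big]\big[(1-\tfrac\theta2-i\xi)^2-\nu^2\big]\Big\}
=(\xi^2+X_k^2)(\xi^2+Y_k^2)-\theta^2\xi^2,$$
where
$$X_k=\sqrt{(\nu+1)^2-\theta^2/4},\qquad Y_k=\sqrt{(\nu-1)^2-\theta^2/4}.$$
Both $X_k$ and $Y_k$ are positive and increase with $k$. By (1.1), $X_0+Y_0>\theta$.

Since $(\xi^2+X_k^2)(\xi^2+Y_k^2)\ge(X_k+Y_k)^2\xi^2$, the multiplier is at least
$$\Big(1-\frac{\theta^2}{(X_0+Y_0)^2}\Big)X_0^2Y_0^2>0 .\qquad∎$$

## 6. Proof of Theorem 2

Let $L=\Delta^2$ and $d\ge8$.

**Proposition 6.1.** *There is $\varepsilon>0$ with the following property. Let*
$$2<s<\max\Big\{\frac{10}3+\varepsilon,\ 2+\frac4{d-2-\theta_d}\Big\}.$$
*Let $P\in\partial\Omega$ and $0<\rho<\rho_0(\Omega)$. Let $u=u_f$, where $f\in C_c^\infty(\mathbb R^d)$ vanishes in $B(P,8\rho)$. Then*
$$\rho^{1-d}\int_{\Omega\cap B(P,\rho)}\frac{|\nabla u|^s}{\delta}\le C\Big(\rho^{-d}\int_{\Omega\cap B(P,8\rho)}|\nabla u|^2\Big)^{s/2},$$
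*with $C$ independent of $P$, $\rho$ and $f$.*

*Proof.* Rescale so that $P=0$ and $\rho=1$, and $\Omega$ coincides with $\{x_d>\eta(x')\}$ in $B_8=B(0,8)$. Extend $u$ by zero to $B_8\setminus\Omega$, so that $u\in H^2(B_8)$. Normalize $\|\nabla u\|_{L^2(B_8)}=1$. Put
$$\Sigma_t=\{x\in\Omega\cap B_1:\ t/2<\delta(x)\le t\}.$$
By summing over dyadic $t$, it suffices to show that
$$\int_{\Sigma_t}|\nabla u|^s\le Ct^{\beta}\quad(0<t\le1)\qquad\text{for some }\beta>1. \tag{6.1}$$

For $\zeta\in C_c^\infty(B_8)$, put $v=\zeta u\in H_0^2(\Omega)$ and $T=2\nabla\zeta\cdot\nabla+\Delta\zeta$. For $\psi\in H_0^2(\Omega)$ we have $\int\Delta u\,\Delta(\zeta\psi)=0$. Hence
$$\int\Delta v\,\Delta\psi=\int Tu\,\Delta\psi-\int\Delta u\,T\psi. \tag{6.2}$$

*Step 1: higher integrability.* Integrate by parts once in the last term of (6.2). Both $u$ and $\psi$ vanish on a fixed fraction of $B_8$. So the Poincaré and Calderón–Zygmund inequalities give, for $r\in\{2,\ell\}$,
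$$\Big|\int\Delta v\,\Delta\psi\Big|\le C\|u\|_{W^{1,r}(B_8)}\|\psi\|_{W^{2,r'}(B_8)}\le C\|\nabla u\|_{L^r(B_8)}\|\Delta\psi\|_{L^{r'}} .$$
Take $\zeta=1$ on $B_7$. The choice $r=2$, $\psi=v$ yields $\|u\|_{H^2(B_7)}\le C$. The choice $r=\ell$ and Theorem 3 yield
$$\|\nabla u\|_{L^4(B_4)}\le C\|\nabla u\|_{L^\ell(B_8)}.$$
These norms are finite, because Theorem 3 applied to $u-f$ shows that $\nabla u\in L^4(\Omega)$.

The same estimate holds, after scaling, on every ball in $B_8$ centered on $\partial\Omega$. Together with interior estimates, this gives
$$\langle\nabla u\rangle_{4,B}\le C\langle\nabla u\rangle_{\ell,8B}\qquad\text{for all balls $B$ with }8B\subset B_8 .$$
Since $\ell<4$, Gehring's lemma raises the exponent on the left. As for any weak reverse Hölder inequality, the exponent on the right can be lowered to $2$. Thus, for some $\varepsilon_0>0$ depending only on $d$ and the Lipschitz constant,
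$$\|\nabla u\|_{L^{4+\varepsilon_0}(B_1)}\le C. \tag{6.3}$$

*Step 2: a boundary layer estimate.* We use a translation argument in the manner of Savaré [Sa]. From now on, take $\zeta\in C_c^\infty(B_6)$ with $\zeta=1$ on $B_5$. Integrating by parts in the first term on the right of (6.2) gives
$$\Big|\int\Delta v\,\Delta\psi\Big|\le C\|\psi\|_{H^1}.$$
For $0<t\le1$, the translate $v^t=v(\cdot-te_d)$ lies in $H_0^2(\Omega)$, and $\|\Delta v^t\|_{L^2}=\|\Delta v\|_{L^2}$. Therefore
$$\|\nabla^2(v-v^t)\|_{L^2}^2=\|\Delta(v-v^t)\|_{L^2}^2=2\int\Delta v\,\Delta(v-v^t)\le C\|v-v^t\|_{H^1}\le Ct .$$
On the strip $\{\eta<x_d<\eta+t\}$ we have $v^t=0$. So the integral of $|\nabla^2v|^2$ over this strip is at most $Ct$. For $t>1$ the same bound is trivial. Since $\nabla v$ has zero trace on the graph, Poincaré's inequality on vertical segments gives
$$\int_{\Sigma_t}|\nabla u|^2\le Ct^3. \tag{6.4}$$

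By (6.3), (6.4) and Hölder's inequality, for $2<s<4+\varepsilon_0$,
$$\int_{\Sigma_t}|\nabla u|^s\le Ct^{3(4+\varepsilon_0-s)/(2+\varepsilon_0)} .$$
This proves (6.1) for $s<(10+2\varepsilon_0)/3$.

*Step 3: the second range.* Let $0<\theta<\theta_d$ and $Q\in\partial\Omega\cap B_2$. Put $y=Q-\epsilon e_d\notin\overline\Omega$, with $\epsilon>0$ small, and take $\psi=|x-y|^{-\theta}v$ in (6.2).

The integrands on the right of (6.2) are supported in $B_6\setminus B_5$, so that side is bounded uniformly in $y$. Apply Lemma 5.1, extended by density, and let $\epsilon\to0$. We get
$$\int v^2|x-Q|^{-\theta-4}dx\le C.$$
For $x\in\Sigma_t$, let $Q$ be a nearest boundary point. Interior estimates give
$$|\nabla u(x)|^2\le Ct^{-d-2}\int_{B(x,t/2)}u^2\le Ct^{\theta+2-d}.$$
Combined with (6.4), this yields
$$\int_{\Sigma_t}|\nabla u|^s\le Ct^{3-(s-2)(d-2-\theta)/2}.$$
The exponent exceeds $1$ when $s<2+4/(d-2-\theta)$. Since $\theta<\theta_d$ is arbitrary, the proposition follows. ∎

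*Proof of Theorem 2.* Let $2<q<s$, with $s$ as in Proposition 6.1. We verify the hypotheses of (K4), as in [S1].

Work in a boundary chart, over a small cube $I_0\subset\mathbb R^{d-1}$. For a small fixed $t_0>0$, define
$$\mathcal Nu(x')=\sup\{|\nabla u(y',\eta(y')+t)|:\ |y'-x'|<t<t_0\}.$$
Let $f\in C_c^\infty(\mathbb R^d)$, and put $F=\mathcal Nu_f$ and $g(x')=|\nabla f(x',\eta(x'))|$.

Let $I$ be a small subcube of side $r$, and let $P\in\partial\Omega$ lie over its center. Put $\rho=C_0r$, with $C_0$ large in terms of $d$ and the Lipschitz constant. Fix $\lambda$, independent of $I$, so that $\lambda I$ contains the projection of $B(P,9\rho)$.

Let $c$ be the mean of $f(x',\eta(x'))$ over $\lambda I$. Take $\chi\in C_c^\infty(B(P,9\rho))$ with $\chi=1$ on $B(P,8\rho)$ and $|\nabla\chi|\le C/\rho$. Set
$$u_1=u_{\chi(f-c)},\qquad u_2=u_f-c-u_1,\qquad F_I=\mathcal Nu_1,\qquad R_I=\mathcal Nu_2 .$$
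Then $F\le F_I+R_I$. By $(D)_2$ and Poincaré's inequality,
$$\langle F_I\rangle_{2,\lambda I}\le C\langle g\rangle_{2,\lambda I}. \tag{6.5}$$

To estimate $R_I$ on $2I$, split the supremum defining it at $t=r$.

* Suppose $t\ge r$. The ball of radius $t$ about $y'$ meets $2I$, so it covers a fixed fraction of $\lambda I$. On this ball, $R_I\ge|\nabla u_2(y',\eta(y')+t)|$. This part of the supremum is therefore at most $C\langle R_I\rangle_{2,\lambda I}$.
* Suppose $t<r$. By interior estimates and Fubini's theorem, the integral over $2I$ of the $s$-th power of this part is at most $C\int_{\Omega\cap B(P,\rho)}|\nabla u_2|^s/\delta$. The function $u_2$ has smooth data vanishing in $B(P,8\rho)$. Proposition 6.1 bounds the last integral by $C|I|\langle R_I\rangle_{2,\lambda I}^s$.

Using $R_I\le F+F_I$ and (6.5), we conclude that
$$\langle R_I\rangle_{s,2I}\le C\langle R_I\rangle_{2,\lambda I}\le C\big(\langle F\rangle_{2,\lambda I}+\langle g\rangle_{2,\lambda I}\big).$$
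Now (K4) and $(D)_2$ give $\|F\|_{L^q(I_0)}\le C\|f\|_{D,q}$.

Cover $\partial\Omega$ by finitely many patches lying over cubes $\frac12I_0$. Change the aperture, and use $(D)_2$ to bound $u_f$ and $\nabla u_f$ on the remaining compact part of $\Omega$. Integrating the gradient along segments also controls $u_f^*$. Thus
$$\|N_1u_f\|_q\le C\|f\|_{D,q}.$$
Existence in $(D)_q$ follows by density, and uniqueness follows from $(D)_2$. The range $2-\varepsilon<q\le2$ is (K1). Finally, Theorem 1 gives $(R)_{q'}$. ∎

## References

[CMM] R. Coifman, A. McIntosh, Y. Meyer, *L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes*, Ann. of Math. 116 (1982).

[DKPV] B. Dahlberg, C. Kenig, J. Pipher, G. Verchota, *Area integral estimates for higher order elliptic equations and systems*, Ann. Inst. Fourier 47 (1997), 1425–1461.

[E] S. Eilertsen, *On weighted fractional integral inequalities*, J. Funct. Anal. 185 (2001).

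[KS1] J. Kilty, Z. Shen, *A bilinear estimate for biharmonic functions in Lipschitz domains*, Math. Ann. 349 (2011); arXiv:0906.0322.

[KS2] J. Kilty, Z. Shen, *The $L^p$ regularity problem on Lipschitz domains*, Trans. Amer. Math. Soc. 363 (2011); arXiv:0904.3906.

[M] V. Maz'ya, *Behaviour of solutions to the Dirichlet problem for the biharmonic operator at a boundary point*, Equadiff IV, Lecture Notes in Math. 703, Springer, 1979.

[MM] I. Mitrea, M. Mitrea, *Multi-Layer Potentials and Boundary Problems for Higher-Order Elliptic Systems in Lipschitz Domains*, Lecture Notes in Math. 2063, Springer, 2013.

[PV] J. Pipher, G. Verchota, *Dilation invariant estimates and the boundary Gårding inequality for higher order elliptic operators*, Ann. of Math. 142 (1995).

[S1] Z. Shen, *Necessary and sufficient conditions for the solvability of the $L^p$ Dirichlet problem on Lipschitz domains*, Math. Ann. 336 (2006); arXiv:math/0509606.

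[S2] Z. Shen, *On estimates of biharmonic functions on Lipschitz and convex domains*, J. Geom. Anal. 16 (2006); arXiv:math/0510053.

[S3] Z. Shen, *The $L^p$ boundary value problems on Lipschitz domains*, Adv. Math. 216 (2007).

[Sa] G. Savaré, *Regularity results for elliptic equations in Lipschitz domains*, J. Funct. Anal. 152 (1998).

[St] E. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[V1] G. Verchota, *Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains*, J. Funct. Anal. 59 (1984).

[V2] G. Verchota, *The Dirichlet problem for the polyharmonic equation in Lipschitz domains*, Indiana Univ. Math. J. 39 (1990).

[V3] G. Verchota, *Potentials for the Dirichlet problem in Lipschitz domains*, Potential Theory (ICPT 94), de Gruyter, 1996.

Theorem numbers for [KS1], [KS2] and [S1] refer to the arXiv versions.
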